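\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\dist}{dist}

\title[Superquadratic KPZ equations]{Global Existence and Gradient Explosion for Superquadratic KPZ Equations in the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H17, 60L30, 35B44, 35B51, 35F21}

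\begin{document}

\begin{abstract}
We consider scalar singular SPDEs on the torus whose nonlinearity is a polynomial of degree $m\ge3$ in the gradient. We prove pathwise global well-posedness, in every dimension and in the full subcritical regime, when the coefficients are bounded and the part of degree $m$ has no non-trivial zero. If that part instead passes from negative to positive values as the solution increases, we prove that bounded solutions can explode in finite time, whatever the noise. We build on the comparison strategy of \cite{ES26,SS26}. Since the supremum norm is supercritical for these equations, we apply comparison at every scale, with steep deterministic profiles in the place of constants. We explain the method for additive noise before treating the general equation.
\end{abstract}

\maketitle

\section{Introduction}

We prove global-in-time well-posedness, and identify a mechanism for its failure, for the renormalised equation
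\begin{equation}\label{eq:main}
(\partial_t-\Delta)u=F(u,\nabla u)+\sigma(u)\xi,\qquad F(r,p)=\sum_{k=0}^mF_k(r,p),\qquad m\ge3,
\end{equation}
on $\R_+\times\T^d$, where $\T=\R/2\pi\mathbb Z$. Here $F_k$ is a homogeneous polynomial of degree $k$ in $p\in\R^d$. Its coefficients, as well as $\sigma$, are smooth functions of $r\in\R$. The noise has parabolic regularity $\theta-2$, where
\begin{equation}\label{eq:subcritical}
\theta_c:=\frac{m-2}{m-1}<\theta<1.
\end{equation}
The lower bound is exactly the condition of subcriticality. Together with the generalised KPZ equation, which is the case $m\le2$, these equations form the natural class of subcritical scalar semilinear equations with function-valued solutions; see \cite[Remark~2.1]{GH19}. Their local theory is provided by regularity structures \cite{H14,BHZ,BCCH}. To our knowledge, global existence in the singular regime has not been established for any $m\ge3$.

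Our starting point is the method introduced by Esquivel and Schwarzfischer \cite{ES26} for the generalised parabolic Anderson model and extended by Sauer and Steele \cite{SS26} to the generalised KPZ equation. It has two parts.
\begin{enumerate}
\item Solutions with constant initial data remain near that constant for a time which does not depend on it. Restarting such barriers repeatedly and using the comparison principle bounds the supremum norm.
\item A bounded solution can be continued. In \cite{SS26} this is shown by expanding around a deterministic profile and removing the critical terms with an integrating factor.
\end{enumerate}
The first part applies to \eqref{eq:main} without change. The second is false in general, as we show below. The reason is that $\partial_tu=\Delta u+|\nabla u|^m$ is invariant under $u\mapsto\ell^{-\theta_c}u(\ell^2\cdot,\ell\,\cdot)$. The critical space is thus $C^{\theta_c}$, which is at the level of $L^\infty$ only if $m=2$. For $m\ge3$ one has to gain more than $\theta_c\ge\frac12$ derivatives, and the local theory gives no access to this gain.

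The main contribution of this article is to obtain the gain from the comparison principle itself. We restart barriers not from constants but from deterministic profiles of large slope $\lambda$. Subcriticality turns out to mean precisely that, next to such a profile, the noise acts like a bounded force of size $\lambda^{m-\delta}$ for some $\delta>0$. Comparison makes the errors of successive steps add up rather than multiply. Hence the solution follows the deterministic flow for much longer than the local existence time, and long enough to inherit its regularising effect. An integrating factor makes that flow a contraction when $F_m$ depends on $u$.

In the following statements, $\cM$ is the closure of the set of renormalised smooth models and $\|Z\|_T$ is the norm of a model on $[-1,T+2]\times\T^d$. We write $u$ for the maximal solution with initial datum $\psi$ and $T_*$ for its existence time. These objects are recalled in Section~\ref{sec:additive}.

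\begin{theorem}\label{thm:global}
Assume that $F_m(r,p)\ne0$ for all $r\in\R$ and $p\ne0$. Let $Z\in\cM$ and let $\psi\in C^\eta(\T^d)$ with $\theta_c<\eta<\theta$.
\begin{enumerate}
\item[(a)] There is $\beta>\theta_c$, depending only on $m$ and $\theta$, with the following property. If $0<t<T_*$, $\|Z\|_t\le M$ and $|u|\le R$ on $[0,t]\times\T^d$, then
\begin{equation}\label{eq:holder}
\|u(t)\|_{C^\beta}\le C(R,M)\,(1+t^{-1/m}).
\end{equation}
In particular, $T_*$ can be finite only if $u$ is unbounded on $[0,T_*)\times\T^d$.
\item[(b)] If $\sigma$ and the coefficients of $F$ belong to $C_b^\infty(\R)$, then $T_*=\infty$. For every $T$, the map $(Z,\psi)\mapsto u\in C([0,T]\times\T^d)$ is locally Lipschitz.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:explosion}
Assume that $F_m(r_1,p)<0<F_m(r_2,p)$ for some $r_1<r_2$ and some $p\in\R^d$. For every $M$ there is a smooth $\psi$ with values in $[r_1,r_2]$ such that, for all $Z\in\cM$ with $\|Z\|_1\le M$,
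\[
T_*\le1\qquad\text{and}\qquad r_1-1\le u\le r_2+1\quad\text{on }[0,T_*)\times\T^d.
\]
\end{theorem}

\begin{remark}
Let $d=1$, let $m$ be odd, write $F_m=f(r)p^m$, and suppose that the coefficients are in $C_b^\infty$. Then all solutions are global if $f$ has no zero. If $f$ takes both signs, then every model admits exploding solutions. This leaves only the borderline case in which $f$ vanishes without changing sign. In general, we make no claim when $F_m$ satisfies neither hypothesis, as happens for an indefinite form independent of $r$ in dimension $d\ge2$.
\end{remark}

\begin{remark}
Both theorems are deterministic and need no symmetry of the model or convexity of $F$. They apply to the BPHZ lift of any noise covered by \cite{CH,HS24}, such as suitable fractional integrals of space-time white noise. For $d=1$ and $m=3$, condition \eqref{eq:subcritical} reads $\theta>\frac12$, so the noise may be arbitrarily close in regularity to space-time white noise, which is critical.

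For spatial white noise on $\T^2$, every degree $m$ is subcritical. The model is then that of the generalised parabolic Anderson model \cite{H14}, supplemented by Wick polynomials of a log-correlated field. For $F=|\nabla u|^4$, the counterterm subtracts a diverging multiple of $\sigma(u)^2|\nabla u|^2$. The regularised Hamiltonians are therefore neither convex nor uniformly coercive.
\end{remark}

The global results that we know of for singular equations with gradient nonlinearities concern at most quadratic growth. They include the KPZ equation \cite{GP17}, singular Hamilton--Jacobi--Bellman equations \cite{ZZZ22}, and the generalised KPZ equation \cite{BGN24,SS26}. The a priori estimates of \cite{Ji26} allow fractional dissipation, for the quadratic Burgers flux and in part of the subcritical range. For equations without a gradient term we refer to \cite{CFW26,SZZ26,ES26}. Superquadratic Hamilton--Jacobi equations have a well-developed H\"older theory \cite{CC10,CS12,Ci22}, in which the right-hand side is a function in some Lebesgue space.

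Several of our tools have classical origins. Adding up one-step errors by monotonicity is the principle behind the convergence theorem of Barles and Souganidis \cite{BS91}. Our deterministic gradient bound is a variant of Bernstein's method with a change of unknown \cite{LSU68}, and expresses a regularising effect of homogeneity in the spirit of \cite{BC81}. Interior gradient blow-up for deterministic equations on an interval is due to Angenent and Fila \cite{AF96}. The idea of using moving barriers of infinite slope, on which Theorem~\ref{thm:explosion} relies, goes back to their work.

Section~\ref{sec:additive} treats $F=F(\nabla u)$ and $\sigma=1$, where the passage between scales can be seen without a change of unknown. Section~\ref{sec:general} proves Theorem~\ref{thm:global} in general and Section~\ref{sec:explosion} proves Theorem~\ref{thm:explosion}. The two lemmas that require computations with regularity structures are proved in Section~\ref{sec:proofs}.

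\section{Global-in-Time Existence for Additive Noise}\label{sec:additive}

We first describe the argument formally, for $F=F(\nabla u)$ and $\sigma=1$. Suppose that $u$ is close to a function of slope $\lambda\gg1$. The Laplacian dominates the nonlinearity only below the length $\ell=\lambda^{-(m-1)}$. In time $\ell^2$ the noise displaces the solution by $\ell^\theta$, so it acts like a force of size
\[
\ell^{\theta-2}=\lambda^{(m-1)(2-\theta)}.
\]
By \eqref{eq:subcritical}, this is $\lambda^{m-\delta}$ for some $\delta>0$.

On the other hand, the deterministic flow turns a datum at distance $\omega$ from a $\lambda$-Lipschitz function into a $C\lambda$-Lipschitz function in time $\omega\lambda^{-m}$. During this time the noise contributes $\lambda^{-\delta}\omega$. We thus lose a constant in the slope and gain a power of $\lambda$ in the distance. Iteration should bring the distance below $\lambda^{-(m-2)}$, which is the threshold corresponding to $C^{\theta_c}$.

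To make this precise we need some facts about the local theory. Everything up to Proposition~\ref{prop:holder} is stated in the generality needed for \eqref{eq:main}. We write $\|\cdot\|$ for the supremum norm on $\T^d$ and $P_t$ for the heat semigroup.

We use the regularity structure associated with \eqref{eq:main} in \cite{BHZ}, with $|\Xi|=\theta-2$.

\begin{definition}
A model is \emph{smooth} if it is obtained from the canonical lift of a smooth, spatially periodic function by an element of the renormalisation group. We denote by $\cM$ the closure of the set of smooth models under convergence on compact sets.
\end{definition}

Fix $\gamma$ with $1+(m-1)(1-\theta)<\gamma<2$, which is possible by \eqref{eq:subcritical}. For $\psi\in C^\eta$, the solution of \eqref{eq:main} is the reconstruction $u$ of the maximal solution in $\cD^{\gamma,\eta}$ of
\begin{equation}\label{eq:fixed}
U=\cG\psi+\cP\mathbf 1_+\bigl[F(U,DU)+\sigma(U)\Xi\bigr].
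\end{equation}
Here $\cG\psi$ is the Taylor lift of $P_t\psi$ and $\cP$ is abstract convolution with the heat kernel. We use the following results from \cite[Theorem~7.8, Proposition~7.11, Corollary~7.12]{H14} and \cite{BCCH}; see also \cite{BB26}.

\begin{prop}\label{prop:local}
Let $Z\in\cM$, $\theta_c<\eta<\theta$ and $\psi\in C^\eta$. Then \eqref{eq:fixed} has a unique maximal solution, and neither $u$ nor $T_*$ changes if $\eta$ is lowered within this range. Moreover:
\begin{enumerate}
\item[(i)] If $T_*<\infty$, then $\|u(t)\|_{C^{\eta'}}$ is unbounded as $t\uparrow T_*$ for every $\eta'\in(\theta_c,\theta)$.
\item[(ii)] If $T<T_*$, then the solution exists beyond $T$ for all models and data in a neighbourhood of $(Z,\psi)$. On that neighbourhood it depends on them in a Lipschitz way, in the norm of $C([0,T]\times\T^d)$.
\item[(iii)] If $Z$ and $\psi$ are smooth, then $u$ is a smooth solution of
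\begin{equation}\label{eq:renormalised}
(\partial_t-\Delta)u=F(u,\nabla u)+\sigma(u)\xi+\sum_{|\tau|<0}c_\tau\Upsilon[\tau](u,\nabla u,\dots).
\end{equation}
Here $\xi$ is the underlying smooth noise, the $c_\tau$ are constants, and the $\Upsilon[\tau]$ are the elementary differentials recalled in Section~\ref{sec:proofs}.
\end{enumerate}
\end{prop}

All our estimates are proved for smooth solutions of \eqref{eq:renormalised}, with constants that involve the model only through its norm. The proofs of the next two lemmas are postponed to Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:comparison}
Let $Z$ be smooth and let $O\subset\T^d$ be open. Let $u$ and $\tilde u$ be smooth solutions of \eqref{eq:renormalised} on $[s,t]\times\T^d$. If $u\le\tilde u$ on $(\{s\}\times\bar O)\cup([s,t]\times\partial O)$, then $u\le\tilde u$ on $[s,t]\times\bar O$.
\end{lemma}

\begin{lemma}\label{lem:step}
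There are exponents $b>m-2$ and $\delta>0$, depending only on $m$ and $\theta$, such that the following holds with $h_\lambda=\lambda^{-m-b}$. For all $R,M$ there are $C$ and $\lambda_*\ge1$ with this property.

Let $\lambda\ge\lambda_*$, let $Z$ be a smooth model of norm at most $M$ on $[s-1,s+2]\times\T^d$, and let $\psi$ be smooth with $\|\psi\|\le R$ and $\|\nabla\psi\|\le\lambda$. Then the solution $u^\psi$ of \eqref{eq:renormalised} started from $\psi$ at time $s$ exists on $[s,s+h_\lambda]$. For $0\le h\le h_\lambda$ it satisfies
\begin{equation}\label{eq:step}
\Bigl\|u^\psi(s+h)-P_h\psi-\int_0^hP_{h-t}F_m(P_t\psi,\nabla P_t\psi)\,dt\Bigr\|\le C\lambda^{-b-\delta}.
\end{equation}
The constants depend on $F$ and $\sigma$ only through bounds on finitely many derivatives of $\sigma$ and of the coefficients of $F$ on $[-R-1,R+1]$.
\end{lemma}

The integral in \eqref{eq:step} is at most of order $\lambda^mh_\lambda=\lambda^{-b}$. So \eqref{eq:step} says that the noise, the counterterms and the lower order terms are together smaller than this by a factor $\lambda^{-\delta}$. It also gives
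\begin{equation}\label{eq:close}
\sup_{h\le h_\lambda}\|u^\psi(s+h)-\psi\|\lesssim\lambda h_\lambda^{1/2}+\lambda^{-b},
\end{equation}
and the right-hand side tends to $0$ as $\lambda\to\infty$.

The next bound is the argument of \cite{ES26,SS26}.

\begin{lemma}\label{lem:sup}
Suppose that $\sigma$ and the coefficients of $F$ are in $C_b^\infty$. For every $M$ there is $T_0>0$ with the following property. If $Z$ is smooth with $\|Z\|_t\le M$ and $u$ is a smooth solution of \eqref{eq:renormalised} on $[0,t]$, then $\|u(t)\|\le\|u(0)\|+\lceil t/T_0\rceil$.
\end{lemma}

\begin{proof}
Let $c\in\R$. Then $u^c-c$ is the solution with zero initial datum of the equation with nonlinearities $F(c+\cdot,\cdot)$ and $\sigma(c+\cdot)$. These satisfy bounds independent of $c$. By \eqref{eq:close} there is $T_0$, independent of $c$ and of the starting time $s$, such that $|u^c-c|\le1$ on $[s,s+T_0]$. Compare $u$ with $u^c$ for $c=\pm\|u(s)\|$ and iterate over $s=0,T_0,2T_0,\dots$.
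\end{proof}

We now turn to the deterministic profiles. Let $I$ be a compact interval. Let $G(r,p)$ be a homogeneous polynomial of degree $m$ in $p$, with coefficients that are smooth near $I$, such that
\begin{equation}\label{eq:G}
G(r,p)\ne0\quad\text{and}\quad\partial_rG(r,p)\le0\qquad\text{for all }r\in I,\ p\ne0.
\end{equation}
For additive noise we will take $G=F_m$. The profiles are the solutions of
\begin{equation}\label{eq:profile}
(\partial_t-\Delta)w=G(w,\nabla w).
\end{equation}
We write $\dist(f,\Lip_\lambda)$ for the uniform distance from $f$ to the set of $\lambda$-Lipschitz functions on $\T^d$.

\begin{lemma}\label{lem:profile}
For smooth initial data with values in $I$, equation \eqref{eq:profile} has a global smooth solution, which remains between the minimum and the maximum of its datum. For any two such solutions, $\|w(t)-\tilde w(t)\|$ and $\|\nabla w(t)\|$ are non-increasing. Furthermore, there is $C_0\ge1$ such that, for all $\lambda,\omega>0$,
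\begin{equation}\label{eq:gradient}
\dist(w(0),\Lip_\lambda)\le\omega\quad\Longrightarrow\quad\|\nabla w(t)\|\le C_0\bigl(\lambda+(\omega/t)^{1/m}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Constants solve \eqref{eq:profile}, which gives the claim about the range. At a positive spatial maximum of $w-\tilde w$ the gradients agree, and $G(w,\nabla w)\le G(\tilde w,\nabla w)$ by \eqref{eq:G}. Hence $\|w-\tilde w\|$ does not increase. Taking for $\tilde w$ a translate of $w$ gives the same for $\|\nabla w\|$, and global existence follows.

To prove \eqref{eq:gradient}, truncate and mollify a Lipschitz approximation of $w(0)$. This produces a solution $g$ with values in $I$ such that $\|\nabla g\|\le\lambda$ and $\|w-g\|\le2\omega$ at time $0$, and hence at all times. Put $p=\nabla w$, $q=\nabla g$ and
\[
L=\partial_t-\Delta-\nabla_pG(w,p)\cdot\nabla.
\]
Fix a unit vector $e$. Differentiating \eqref{eq:profile} and using Euler's identity, we find
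\[
L(e\cdot\nabla w)=\partial_rG(w,p)\,e\cdot p,\qquad L(w-g)=-(m-1)G(w,p)-G(g,q)+\nabla_pG(w,p)\cdot q.
\]
On the connected set $I\times\{p:e\cdot p>0\}$ the function $G$ has a constant sign $\varsigma$, and $|G|\gtrsim|p|^m$. Since $|q|\le\lambda$, there are $c,A_0>0$, independent of $e$, such that
\begin{equation}\label{eq:signs}
e\cdot p\ge A_0\lambda\quad\Longrightarrow\quad L(e\cdot\nabla w)\le0\quad\text{and}\quad\varsigma L(w-g)\le-c|p|^m.
\end{equation}
For $A\ge A_0$, set
\[
B(t)=A\bigl(\lambda+(\omega/t)^{1/m}\bigr),\qquad Y=e\cdot\nabla w+\varsigma B\,\frac{w-g}{2\omega}-2B.
\]
Then $Y<0$ for small $t>0$. Suppose that $Y$ vanishes somewhere, and consider a zero at the first such time. There $LY\ge0$, and $e\cdot p\ge B$ because $|w-g|\le2\omega$. We also have $|B'|\le B/(mt)$ and $B^m\ge A^m\omega/t$. Thus \eqref{eq:signs} gives
\[
LY\le-\frac{cB^{m+1}}{2\omega}+3|B'|\le\frac Bt\Bigl(\frac3m-\frac{cA^m}2\Bigr).
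\]
This is negative once $A$ is large, a contradiction. Therefore $e\cdot\nabla w\le3B$ for every $e$.
\end{proof}

The following definition records the only property of the rough solution that the H\"older estimate uses.

\begin{definition}\label{def:tracks}
Let $I_0\subset I$ be a compact interval. A smooth function $v\colon[0,T]\times\T^d\to I_0$ \emph{tracks} \eqref{eq:profile} with constants $(C_1,\lambda_1)$ if the following holds. For all $\lambda\ge\lambda_1$, all $0\le s<t\le T$, and every smooth solution $w$ of \eqref{eq:profile} on $[s,t]$ with values in $I_0$ and $\|\nabla w(s)\|\le\lambda$, one has
\begin{equation}\label{eq:tracks}
\|v(t)-w(t)\|\le\|v(s)-w(s)\|+C_1\lambda^{-\delta}\bigl(\lambda^m(t-s)+\lambda^{-b}\bigr)
\end{equation}
whenever the right-hand side is at most $1$.
\end{definition}

\begin{prop}\label{prop:holder}
Put $\beta=b/(1+b)$, so that $\beta>\theta_c$. If $v$ tracks \eqref{eq:profile}, then
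\[
\|v(t)\|_{C^\beta}\le C(1+t^{-1/m}),\qquad0<t\le T,
\]
where $C$ depends only on $G$, $I$, $b$, $\delta$, $C_1$ and $\lambda_1$.
\end{prop}

\begin{proof}
Let $\omega_0=\max(1,|I_0|)$. We first show that there are $A\ge2$ and $\lambda_2\ge1$ such that, whenever $\lambda\ge\lambda_2$, $\lambda^{-b}\le\omega\le\omega_0$ and $t=s+\omega\lambda^{-m}\le T$,
\begin{equation}\label{eq:improve}
\dist(v(s),\Lip_\lambda)\le\omega\quad\Longrightarrow\quad\dist(v(t),\Lip_{A\lambda})\le A\lambda^{-\delta}\omega.
\end{equation}

Let $w$ solve \eqref{eq:profile} with $w(s)=v(s)$, and put $t_j=s+2^{-j}\omega\lambda^{-m}$ for $j\ge0$. By \eqref{eq:gradient},
\[
\|\nabla w(t_{j+1})\|\le\mu_j:=3C_02^{j/m}\lambda.
\]
We apply \eqref{eq:tracks} on $[t_{j+1},t_j]$ with slope $\mu_j$. The error term is
\[
C_1\mu_j^{-\delta}\bigl(\mu_j^m2^{-j-1}\omega\lambda^{-m}+\mu_j^{-b}\bigr)\lesssim2^{-j\delta/m}\lambda^{-\delta}\omega.
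\]
The sum of these terms over $j$ is $O(\lambda^{-\delta}\omega)$, which is at most $\frac12$ if $\lambda_2$ is large. By continuity, $\|v(t_j)-w(t_j)\|\to0$ as $j\to\infty$. We may therefore start at a large index and apply \eqref{eq:tracks} successively down to $j=0$, the proviso being met at each step. Letting the starting index tend to infinity gives $\|v(t)-w(t)\|\lesssim\lambda^{-\delta}\omega$. Since $\|\nabla w(t)\|\le\mu_0$, this proves \eqref{eq:improve}.

We now iterate. Fix $t\in(0,T]$ and take any $\nu_0$ such that
\begin{equation}\label{eq:nu}
\nu_0\ge\max(\lambda_2,\omega_0),\qquad\nu_0^{\delta/2}\ge A^{1+b},\qquad2\omega_0\nu_0^{-m}\le t.
\end{equation}
Define
\[
\nu_n=A^n\nu_0,\qquad\omega_{n+1}=\max\bigl(A\nu_n^{-\delta}\omega_n,\ \nu_{n+1}^{-b}\bigr).
\]
Then $\nu_n^{-b}\le\omega_n\le\omega_0$ for all $n$. The numbers $x_n=\omega_n\nu_n^b$ satisfy
\[
x_0\le\nu_0^{1+b},\qquad1\le x_{n+1}\le\max(\nu_0^{-\delta/2}x_n,1).
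\]
Hence $x_N=1$ for $N=\lceil2(1+b)/\delta\rceil$, a number that does not depend on $\nu_0$.

By \eqref{eq:nu}, the time $s=t-\sum_{n<N}\omega_n\nu_n^{-m}$ is non-negative, and trivially $\dist(v(s),\Lip_{\nu_0})\le\omega_0$. Applying \eqref{eq:improve} $N$ times gives $\dist(v(t),\Lip_{\nu_N})\le\nu_N^{-b}$. Since $\nu_0$ was only required to be large enough, we obtain
\[
\dist(v(t),\Lip_\lambda)\le\lambda^{-b}\qquad\text{for all }\lambda\ge\Lambda:=C(1+t^{-1/m}).
\]
For $x\ne x'$, choose $\lambda=\max(\Lambda,|x-x'|^{-1/(1+b)})$. Then
\[
|v(t,x)-v(t,x')|\le2\lambda^{-b}+\lambda|x-x'|\le3|x-x'|^\beta+\Lambda|x-x'|,
\]
which is the desired bound.
\end{proof}

For the rest of this section we assume that $F$ does not depend on $r$, that $\sigma=1$, and that $F_m(p)\ne0$ for $p\ne0$.

\begin{lemma}\label{lem:tracks_additive}
Let $Z$ be smooth with $\|Z\|_T\le M$, and let $u$ be a smooth solution of \eqref{eq:renormalised} on $[0,T]$ with $|u|\le R$. Then $u$ tracks \eqref{eq:profile} for $G=F_m$, $I_0=[-R,R]$ and $I=[-R-1,R+1]$, with constants depending only on $R$ and $M$.
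\end{lemma}

\begin{proof}
Let $w$ be as in Definition~\ref{def:tracks}. Suppose that $E=\|u(s')-w(s')\|\le1$ at some time $s'\ge s$, and put $\psi=w(s')+E$. Then $\psi\ge u(s')$ and $\|\nabla\psi\|\le\lambda$.

The function $w+E$ solves \eqref{eq:profile}, which is an instance of \eqref{eq:renormalised} with vanishing noise and no counterterms. So Lemma~\ref{lem:step} applies both to $u^\psi$ and to $w+E$, with the same explicit terms in \eqref{eq:step}. Together with Lemma~\ref{lem:comparison}, this gives
\[
u(s'+h)\le u^\psi(s'+h)\le w(s'+h)+E+C\lambda^{-b-\delta},\qquad h\le h_\lambda.
\]
The lower bound is obtained in the same way. We cover $[s,t]$ by at most $1+(t-s)/h_\lambda$ such steps and add the errors, which gives \eqref{eq:tracks}.
\end{proof}

\begin{theorem}\label{thm:additive}
Theorem~\ref{thm:global} holds if $F$ does not depend on $r$ and $\sigma=1$.
\end{theorem}

\begin{proof}
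Fix $t<T_*$ and $\eta'\in(\theta_c,\eta)$. Choose smooth models $Z_n\to Z$ and smooth data $\psi_n\to\psi$ in $C^{\eta'}$. By Proposition~\ref{prop:local}, for large $n$ the corresponding solutions $u_n$ are smooth solutions of \eqref{eq:renormalised} on $[0,t]$, and they converge uniformly to $u$.

Under the assumptions of (a), we have $\|Z_n\|_t\le M+1$ and $|u_n|\le R+1$ for large $n$. Lemma~\ref{lem:tracks_additive} and Proposition~\ref{prop:holder} give \eqref{eq:holder} for $u_n$. By lower semicontinuity of the H\"older norm, it also holds for $u$. If $T_*$ were finite and $u$ bounded, then $\|u(t)\|_{C^\beta}$ would stay bounded as $t\uparrow T_*$. Since $\beta>\theta_c$, this contradicts Proposition~\ref{prop:local}(i).

For (b), suppose that $T_*<\infty$. Apply Lemma~\ref{lem:sup} to $u_n$ with $M=\|Z\|_{T_*}+1$ and pass to the limit. This yields $\|u(t)\|\le\|\psi\|+\lceil T_*/T_0\rceil$ for all $t<T_*$, contradicting (a). The Lipschitz dependence now follows from Proposition~\ref{prop:local}(ii).
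\end{proof}

\section{Global-in-Time Existence for the General Equation}\label{sec:general}

We return to \eqref{eq:main} and assume throughout this section that $F_m(r,p)\ne0$ for $p\ne0$.

Multiplicative noise causes no new difficulty, because we only use that \eqref{eq:renormalised} preserves order. The difficulty is the dependence of $F_m$ on $r$. Two solutions of $(\partial_t-\Delta)\bar u=F_m(\bar u,\nabla\bar u)$ with slope $\lambda$ may separate at rate $\lambda^m$. Each dyadic time interval in the proof of \eqref{eq:improve} could then multiply the accumulated error by $e^{C\omega}$. When $\omega$ is not small, this outweighs the factor $2^{-j\delta/m}$.

We remove this growth with an integrating factor. For an increasing function $\Phi$, define $G$ by
\begin{equation}\label{eq:defG}
G(\Phi(r),p)=\Phi'(r)^{1-m}F_m(r,p).
\end{equation}
By the chain rule and homogeneity, $w=\Phi(\bar u)$ solves \eqref{eq:profile} if and only if
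\begin{equation}\label{eq:ubar}
(\partial_t-\Delta)\bar u=F_m(\bar u,\nabla\bar u)+\frac{\Phi''(\bar u)}{\Phi'(\bar u)}|\nabla\bar u|^2.
\end{equation}
Since $m\ge3$, the last term is of lower order and does not appear in \eqref{eq:step}. We are therefore free to choose $\Phi$. We never transform the singular equation itself, so its renormalisation does not have to be compatible with this choice.

\begin{lemma}\label{lem:Phi}
Let $R>0$ and $J=[-R-1,R+1]$. There is a smooth function $\Phi$ on $\R$, with $\Phi'>0$ everywhere and $\Phi'\ge1$ on $J$, such that the function $G$ in \eqref{eq:defG} satisfies \eqref{eq:G} on $I=\Phi(J)$.
\end{lemma}

\begin{proof}
The first condition in \eqref{eq:G} holds for any such $\Phi$. The second is equivalent to
\[
\partial_rF_m(r,p)\le(m-1)\frac{\Phi''(r)}{\Phi'(r)}F_m(r,p),\qquad r\in J,\ |p|=1.
\]
If $d=1$, then $F_m=f(r)p^m$ with $f$ nowhere zero, and $\Phi'=C|f|^{1/(m-1)}$ gives equality. If $d\ge2$, then $F_m$ has a constant sign $\varsigma$ on the connected set $\R\times(\R^d\setminus\{0\})$. We take $\Phi'=Ce^{\varsigma Kr}$, where $K$ is the maximum of $|\partial_rF_m|/|F_m|$ over $r\in J$ and $|p|=1$. In both cases $\Phi'\ge1$ on $J$ if $C$ is large.
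\end{proof}

\begin{lemma}\label{lem:tracks}
Let $Z$ be smooth with $\|Z\|_T\le M$, and let $u$ be a smooth solution of \eqref{eq:renormalised} on $[0,T]$ with $|u|\le R$. Let $\Phi$, $G$ and $I$ be as in Lemma~\ref{lem:Phi}, and put $I_0=\Phi([-R,R])$. Then $v=\Phi(u)$ tracks \eqref{eq:profile}, with constants depending only on $R$ and $M$.
\end{lemma}

\begin{proof}
Let $w$ be as in Definition~\ref{def:tracks}. By Lemma~\ref{lem:profile}, $\|\nabla w\|\le\lambda$ on $[s,t]$. Suppose that $E=\|v(s')-w(s')\|\le1$ at some time $s'\in[s,t]$. Since $\Phi'\ge1$ on $J$, the function $w(s')+E$ takes values in $I$, and
\[
\psi=\Phi^{-1}(w(s')+E)
\]
satisfies $\psi\ge u(s')$, $\|\psi\|\le R+1$ and $\|\nabla\psi\|\le\lambda$.

Let $w^+$ solve \eqref{eq:profile} with $w^+(s')=w(s')+E$. By Lemma~\ref{lem:profile}, $w^+\le w+E$ at all later times. The function $\bar u=\Phi^{-1}(w^+)$ solves \eqref{eq:ubar} with datum $\psi$. This is an equation of the form \eqref{eq:renormalised}, with vanishing noise, no counterterms, and the same part $F_m$ of degree $m$. Applying Lemma~\ref{lem:step} to $u^\psi$ and to $\bar u$, and then Lemma~\ref{lem:comparison}, we get
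\[
u(s'+h)\le u^\psi(s'+h)\le\bar u(s'+h)+C\lambda^{-b-\delta},\qquad h\le h_\lambda.
\]
As $\Phi$ is increasing and locally Lipschitz, it follows that
\[
v(s'+h)\le w^+(s'+h)+C_1\lambda^{-b-\delta}\le w(s'+h)+E+C_1\lambda^{-b-\delta}.
\]
Starting from $w(s')-E$ gives the matching lower bound.

Thus $\|v-w\|$ grows by at most $C_1\lambda^{-b-\delta}$ in each of at most $1+(t-s)\lambda^{m+b}$ steps. If the right-hand side of \eqref{eq:tracks} is at most $1$, then $E\le1$ at the beginning of every step, and \eqref{eq:tracks} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
For smooth models and data, Lemma~\ref{lem:tracks} and Proposition~\ref{prop:holder} bound $\|\Phi(u(t))\|_{C^\beta}$ by $C(R,M)(1+t^{-1/m})$. Since $\Phi^{-1}$ is $1$-Lipschitz on $I$, this gives \eqref{eq:holder}. The remaining steps in the proof of Theorem~\ref{thm:additive} use only this bound, Proposition~\ref{prop:local} and Lemma~\ref{lem:sup}. They therefore apply to \eqref{eq:main} as they stand.
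\end{proof}

\section{Explosion of Bounded Solutions}\label{sec:explosion}

Suppose now that $F_m(r_1,p)<0<F_m(r_2,p)$ with $r_1<r_2$. In a steep front rising from $r_1$ to $r_2$, the upper levels and the lower levels then move towards each other. We show that, as long as the solution exists, a plateau at height $r_2$ advances at unit speed regardless of what lies in front of it. The same holds at height $r_1$, and the solution must cease to exist before the two plateaus meet.

The barrier that we use has unbounded slope, whereas Lemma~\ref{lem:step} requires a global Lipschitz bound. We therefore apply that lemma only to a test function adapted to the point of first contact, and use the local form of Lemma~\ref{lem:comparison}.

\begin{proof}[Proof of Theorem~\ref{thm:explosion}]
By continuity and homogeneity, we may assume that $p=k\in\mathbb Z^d\setminus\{0\}$. Put $f(r)=F_m(r,k)$ and let $y=k\cdot x$, taken modulo $2\pi$ in $(-\pi,\pi]$. Choose $0<\eps<\min\bigl(1,(r_2-r_1)/2\bigr)$ such that $f>0$ on $[r_2-\eps,r_2]$ and $f<0$ on $[r_1,r_1+\eps]$.

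Let $\rho>0$ satisfy $\rho^{1/4}\le\eps/4$. It will be taken small depending on $M$, $\eps$, $k$ and the nonlinearities. For $0<g\le\rho/4$, let $\psi$ be a smooth function of $y$ with values in $[r_1,r_2]$ such that
\[
\psi=r_1\ \text{ for }-1\le y\le-g,\qquad\psi=r_2\ \text{ for }g\le y\le1.
\]
In the first two steps, $Z$ is a smooth model with $\|Z\|_1\le M+1$, and $u$ is a smooth solution of \eqref{eq:renormalised} with datum $\psi$.

\emph{Step 1: the plateaus persist.} Fix a smooth function $\psi_-$ of $y$ with values in $[r_1,r_2]$, equal to $r_2$ on $[\rho/2,\rho]$ and to $r_1$ outside $[\rho/4,1]$. Then $\psi_-\le\psi$ for every admissible $g$. Choose $\psi_+\ge\psi$ symmetrically, equal to $r_1$ on $[-\rho,-\rho/2]$.

We apply \eqref{eq:close} to $\psi_\pm$ and then use Lemma~\ref{lem:comparison}. This gives $T_1\in(0,1]$, independent of $g$ and $Z$, such that for $t\le T_1$, as long as $u$ exists,
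\begin{equation}\label{eq:plateau}
\begin{gathered}
r_1-1\le u\le r_2+1,\\
u\ge r_2-\tfrac\eps2\ \text{ for }y\in[\tfrac\rho2,\rho],\qquad u\le r_1+\tfrac\eps2\ \text{ for }y\in[-\rho,-\tfrac\rho2].
\end{gathered}
\end{equation}
We now fix $g=\min(T_1,\rho/4)$.

\emph{Step 2: the solution does not exist on $[0,g]$.} Assume that it does, and define
\[
B(t,x)=r_2-\eps+(y-g+t)^{1/4}\quad\text{on}\quad\Omega=\{0\le t\le g,\ g-t\le y\le\rho\}.
\]
Then $B\le r_2-3\eps/4$ on $\Omega$. We claim that $u>B$ on $\Omega$.

This holds at $t=0$. If the claim fails, there is a first time $t_0>0$ and a point $x_0$ such that $u(t_0,x_0)=B(t_0,x_0)$ and $u\ge B$ on $\Omega\cap\{t\le t_0\}$. Put $y_0=k\cdot x_0$ and $a=y_0-g+t_0$. By \eqref{eq:plateau}, $a\le y_0<\rho/2$. Also $a>0$, because $u(t_0,\cdot)$ is Lipschitz and $B(t_0,\cdot)$ has infinite slope at $y=g-t_0$.

For a large fixed constant $K$, set
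\[
\lambda=Ka^{-3/4},\qquad h=\min(t_0,h_\lambda),\qquad s=t_0-h,\qquad O=\{|y-y_0|<a/2\}.
\]
Since $m+b>4$, we have $h_\lambda\le\lambda^{-4}\le a^3\le a/4$. Hence $[s,t_0]\times\bar O\subset\Omega$.

Let $\iota=1$ if $s=0$, and $\iota=0$ otherwise. On $\bar O$ define
\[
\varphi(x)=B(s,x)+a^{1/4}\Bigl(\frac\iota8-\frac{(y-y_0)^2}{a^2}\Bigr).
\]
Then $\varphi\le u(s)$ on $\bar O$. For $s>0$ this follows from $u\ge B$, and for $s=0$ it follows from $u(0)=r_2$ on $\bar O$. Cutting off $\varphi-B(t_0,x_0)$ at scale $a$, we extend $\varphi$ to a smooth function on $\T^d$ with
\[
\|\varphi\|\lesssim1,\qquad\|\nabla\varphi\|\lesssim a^{-3/4},\qquad\|\nabla^2\varphi\|\lesssim a^{-7/4}.
\]
We fix $K$ so that $\|\nabla\varphi\|\le\lambda$. Then $\|\nabla^2\varphi\|\lesssim\lambda^{7/3}$, and $\lambda$ is as large as we wish if $\rho$ is small.

For $0\le t\le h'\le h_\lambda$, these bounds and $h_\lambda^{1/2}\le\lambda^{-2}$ give
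\begin{align*}
\|P_{h'}\varphi-\varphi\|&\lesssim h_\lambda\lambda^{7/3}\le\lambda^{-b-2/3},\\
\|P_{h'-t}F_m(P_t\varphi,\nabla P_t\varphi)-F_m(\varphi,\nabla\varphi)\|&\lesssim h_\lambda^{1/2}\lambda^{m+4/3}\le\lambda^{m-2/3}.
\end{align*}
Let $u^\varphi$ be the solution started from $\varphi$ at time $s$, and put $\delta'=\min(\delta,2/3)$. By Lemma~\ref{lem:step},
\begin{equation}\label{eq:euler}
u^\varphi(s+h')=\varphi+h'F_m(\varphi,\nabla\varphi)+O(\lambda^{-b-\delta'}),\qquad0\le h'\le h_\lambda.
\end{equation}

On $[s,t_0]\times\partial O$, this implies
\[
u^\varphi\le B(s,\cdot)-\tfrac18a^{1/4}+O(\lambda^{-b})\le B(s,\cdot)\le B\le u.
\]
Here we used that $a^{1/4}$ is comparable to $\lambda^{-1/3}$, that $b>1$, and that $B$ increases in time. Lemma~\ref{lem:comparison} now yields $u(t_0,x_0)\ge u^\varphi(t_0,x_0)$.

At $x_0$ we have $\varphi\in[r_2-\eps,r_2]$, and $\nabla\varphi$ is a positive multiple of $k$ of size comparable to $\lambda$. Therefore $F_m(\varphi,\nabla\varphi)(x_0)\ge c\lambda^m$ for some fixed $c>0$. Moreover, $B(t_0,x_0)-B(s,x_0)\lesssim h\lambda$. For large $\lambda$, \eqref{eq:euler} thus gives
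\[
0=u(t_0,x_0)-B(t_0,x_0)\ge\frac\iota8a^{1/4}+\frac c2h\lambda^m-O(\lambda^{-b-\delta'}).
\]
If $s=0$, the first term on the right exceeds the error term. If $s>0$, then $h\lambda^m=\lambda^{-b}$ and the second term exceeds it. In both cases we have a contradiction once $\rho$ is small, which proves the claim.

Taking $t=g$ and $x=0$ gives $u(g,0)>r_2-\eps$. The same argument with all inequalities reversed applies to the barrier
\[
r_1+\eps-(t-g-y)^{1/4}\quad\text{on}\quad\{0\le t\le g,\ -\rho\le y\le t-g\}.
\]
Its gradient is again a positive multiple of $k$, and $f$ is negative on its range. We obtain $u(g,0)<r_1+\eps$, which is incompatible with the first bound.

\emph{Step 3: general models.} Let $Z\in\cM$ with $\|Z\|_1\le M$, and take smooth models $Z_n\to Z$. If $T_*>g$, then by Proposition~\ref{prop:local} the solutions for $Z_n$ would be smooth on $[0,g]$ for large $n$, contrary to Step~2. Hence $T_*\le g\le1$. The first bound in \eqref{eq:plateau} passes to the limit on every interval $[0,t]$ with $t<T_*$.
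\end{proof}

\section{Proof of Lemmas~\ref{lem:comparison} and~\ref{lem:step}}\label{sec:proofs}

It remains to prove the two statements that involve the regularity structure. For the first, the issue is that polynomial decorations make $\Upsilon[\tau]$ depend on higher derivatives of $u$. We check by power counting that this does not happen in negative degree.

\begin{proof}[Proof of Lemma~\ref{lem:comparison}]
Every tree can be written as $\tau=X^k\zeta\prod_j\cI_{n_j}\tau_j$ with $\zeta\in\{\mathbf1,\Xi\}$. Its degree is
\[
|\tau|=|k|+|\zeta|+\sum_j\bigl(|\tau_j|+2-|n_j|\bigr),
\]
where multi-indices are measured in the parabolic scaling. The elementary differentials of \cite{BCCH} are defined recursively by
\[
\Upsilon[\tau]=\Bigl(\prod_j\Upsilon[\tau_j]\Bigr)\,\partial^k\Bigl(\prod_jD_{n_j}\Bigr)N_\zeta,\qquad N_{\mathbf1}=F,\quad N_\Xi=\sigma.
\]
Here $D_n$ differentiates with respect to the variable $\partial^nu$, and $\partial^k$ is the total derivative. Thus $\Upsilon[\tau]$ is a polynomial in the variables $\partial^nu$, $n\ne0$, whose coefficients are smooth functions of $u$.

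Give $\partial^nu$ the weight $|n|-\theta>0$, and give the coefficients weight $0$. We claim that every monomial in $\Upsilon[\tau]$ has weight at most $|\tau|+2-\theta$.

Monomials in $N_\zeta$ have weight at most $|\zeta|+2-\theta$. This is clear for $\sigma$, and for $F$ it is the inequality $m(1-\theta)\le2-\theta$, which follows from \eqref{eq:subcritical}. The operator $\partial^k$ raises the weight by at most $|k|$. The operator $D_n$ lowers it by $|n|-\theta$ if $n\ne0$, and preserves it if $n=0$. By induction, the operator $D_{n_j}$ and the factor $\Upsilon[\tau_j]$ together raise it by at most $|\tau_j|+2-|n_j|$. Summing these contributions proves the claim.

If $|\tau|<0$, all monomials therefore have weight less than $2-\theta$, so none contains a variable $\partial^nu$ with $|n|\ge2$. The right-hand side of \eqref{eq:renormalised} is then a smooth function of $(t,x,u,\nabla u)$. The difference $u-\tilde u$ solves a linear parabolic equation with bounded coefficients, and the lemma follows from the maximum principle.
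\end{proof}

For the second lemma, the point is to choose the time interval so that the heat flow of a $\lambda$-Lipschitz datum has weighted norm of order one.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
By translating the model, we may assume that $s=0$. Since $m(1-\theta_c)=2-\theta_c>2-\theta$, we can fix $\eta\in(\theta_c,\theta)$ so close to $\theta_c$ that
\[
a:=m(1-\eta)>2-\theta.
\]
Then $1<a<2$. We set
\[
\kappa=2-a-\eta=1-(m-1)(1-\eta),\qquad b=\frac2{1-\eta}-m,\qquad\bar\gamma=\gamma-1-(m-1)(1-\theta).
\]
From $\eta>\theta_c$ we get $\kappa>0$ and $b>m-2$. The choice of $\gamma$ and \eqref{eq:subcritical} give $\bar\gamma>0$ and $\bar\gamma+2>\gamma$. With $T=h_\lambda=\lambda^{-2/(1-\eta)}$, we have
\begin{equation}\label{eq:T}
\lambda=T^{(\eta-1)/2},\qquad T^{(2-a)/2}=\lambda^mT=\lambda^{-b}.
\end{equation}
We write $\|\cdot\|_{\gamma,\eta;T}$ for the norm of $\cD^{\gamma,\eta}$ on times up to $T$, as in \cite[Sections~6 and~7]{H14}. All constants below are uniform in $\lambda\ge1$.

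For $0<t\le T$ and every multi-index $n\ne0$, \eqref{eq:T} gives
\[
\|\partial^nP_t\psi\|\lesssim\lambda t^{(1-|n|)/2}\le t^{(\eta-|n|)/2}.
\]
The weighted norm only compares points whose parabolic distance is at most the square root of their times. Taylor's formula therefore yields
\begin{equation}\label{eq:Gpsi}
\|\cG\psi\|_{\gamma,\eta;T}\lesssim1+R.
\end{equation}

Let $U\in\cD^{\gamma,\eta}$ take values in the solution sector. Then $DU\in\cD^{\gamma-1,\eta-1}$ takes values in a sector of regularity $\theta-1$. The rules for products, compositions and derivatives \cite[Propositions~6.12, 6.13 and~6.15]{H14} give the following memberships, after truncation at order $\bar\gamma$.
\[
\begin{array}{lcc}
\hline
\text{term}&\text{space}&\text{regularity of the sector}\\
\hline
F_k(U,DU),\ 0\le k\le m&\cD^{\bar\gamma,-k(1-\eta)}&-k(1-\theta)\\
\sigma(U)\Xi&\cD^{\bar\gamma,\theta-2}&\theta-2\\
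\hline
\end{array}
\]
Each of these maps is bounded and Lipschitz on the ball $\|U-\cG\psi\|_{\gamma,\eta;T}\le1$. By \eqref{eq:Gpsi}, the constants depend only on $R$, $M$ and finitely many derivatives of the coefficients on $[-R-1,R+1]$. For $k<m$ we have $k(1-\eta)<1<2-\theta$. Hence
\[
F_m(U,DU)\in\cD^{\bar\gamma,-a},\qquad N(U):=\sum_{k<m}F_k(U,DU)+\sigma(U)\Xi\in\cD^{\bar\gamma,\theta-2}.
\]

We use the Schauder estimate of \cite[Theorem~7.1 and Lemma~7.3]{H14} in the following form. Let $1<a'<2$, and let $V\in\cD^{\bar\gamma,-a'}$ take values in a sector of regularity at least $-a'$. Then, for $0\le\eta'<2-a'$ and $T\le1$,
\begin{equation}\label{eq:schauder}
\|\cP\mathbf1_+V\|_{\gamma,\eta';T}\lesssim T^{(2-a'-\eta')/2}\|V\|_{\bar\gamma,-a';T}.
\end{equation}

First take $\eta'=\eta$ and $a'\in\{a,2-\theta\}$. Since $\theta-\eta>\kappa$, the second term on the right of \eqref{eq:fixed} has norm and Lipschitz constant $O(T^{\kappa/2})$ on the above ball. For large $\lambda$, problem \eqref{eq:fixed} is therefore a contraction on this ball, and its solution satisfies
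\begin{equation}\label{eq:small}
\|U-\cG\psi\|_{\gamma,\eta;T}\lesssim T^{\kappa/2}.
\end{equation}
By Proposition~\ref{prop:local}(iii), its reconstruction is $u^\psi$.

We now write
\[
U-\cG\psi-\cP\mathbf1_+F_m(\cG\psi,D\cG\psi)=\cP\mathbf1_+\bigl[F_m(U,DU)-F_m(\cG\psi,D\cG\psi)\bigr]+\cP\mathbf1_+N(U).
\]
The modelled distribution $F_m(\cG\psi,D\cG\psi)$ takes values in the polynomial sector, so its reconstruction is $F_m(P_t\psi,\nabla P_t\psi)$. The reconstruction of the left-hand side is thus the function estimated in \eqref{eq:step}.

In a function-like sector, the reconstruction is the coefficient of $\mathbf1$, which is bounded by the norm $\|\cdot\|_{\gamma,0;T}$. We apply \eqref{eq:schauder} with $\eta'=0$, using $a'=a$ and \eqref{eq:small} for the first term on the right, and $a'=2-\theta$ for the second. By \eqref{eq:T}, the resulting bound is a constant times
\[
T^{(2-a)/2}T^{\kappa/2}+T^{\theta/2}=\lambda^{-b}\bigl(T^{\kappa/2}+T^{(a+\theta-2)/2}\bigr).
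\]
This proves \eqref{eq:step} with $\delta=\min(\kappa,a+\theta-2)/(1-\eta)>0$.
\end{proof}

\end{document}
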